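\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}(\kappa,\tau)}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\SL}{\widetilde{\mathrm{SL}}_2(\R)}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{Boundary value problems on mean convex domains and constant mean curvature disks in homogeneous three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study embedded surfaces of nonzero constant mean curvature in three-dimensional Lie groups with a left invariant metric. By solving a boundary value problem on the mean convex side and using the Reilly formula, we obtain area and curvature estimates for surfaces of zero flux and arbitrary topology. This extends the extrinsic curvature estimate of Meeks and Tinaglia for disks in $\R^3$. As an application, we show that the Heisenberg group contains no properly embedded plane of nonzero constant mean curvature, and we determine the mean curvatures for which $\SL$ contains such a plane.
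\end{abstract}
\maketitle

\section{Introduction}

Over the last decades, the global theory of embedded surfaces of constant mean curvature $H>0$ has been carried from $\R^3$ to other homogeneous three-manifolds, see the surveys \cite{MP,MPT}. One of its starting points is a theorem of W.~Meeks \cite{Me}: {\it No properly embedded surface of nonzero constant mean curvature in $\R^3$ has finite topology and exactly one end.} In particular, no such surface is a plane, by which we mean a surface diffeomorphic to $\R^2$.

The theorem was extended to $\HH^3$ for $H>1$ by N.~Korevaar, R.~Kusner, W.~Meeks and B.~Solomon \cite{KKMS}. In $\HH^2\times\R$ it was proved for $H>1/\sqrt3$ by B.~Nelli and H.~Rosenberg \cite{NR}, and for $H>1/2$ by J.~Espinar, J.~G\'alvez and H.~Rosenberg \cite{EGR}. Meeks conjectured that it holds in every homogeneous manifold diffeomorphic to $\R^3$ when $H$ is above the critical mean curvature; see the lists of open problems in \cite{MP,MPT}. The proofs just quoted rest on Alexandrov reflection. The Heisenberg group $\Nil$ and the group $\SL$ admit no reflections, and to our knowledge the question was open there even for planes.

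A local form of Meeks' theorem is due to W.~Meeks and G.~Tinaglia \cite[Theorem~1.1]{MT1}. They proved that a compact embedded disk $\Sigma\subset\R^3$ of constant mean curvature $H\geq H_0>0$ satisfies
\begin{equation}\label{mt}
|A|(p)\leq C(H_0,\delta)\qquad\text{whenever } d(p,\partial\Sigma)\geq\delta .
\end{equation}
Here $A$ is the second fundamental form and $d$ is the ambient distance. Their main step, \cite[Theorem~2.2]{MT1}, treats surfaces of genus zero with zero flux and a bounded number of boundary components. It analyzes the multi-valued graphs that form near a point of large curvature. An extension to disks in locally homogeneous manifolds is announced in \cite{MT1}, but we know of no published proof.

In this paper, we prove \eqref{mt} in every metric Lie group, that is, in every simply connected three-dimensional Lie group with a left invariant metric. Every simply connected homogeneous three-manifold other than a product $S^2\times\R$ is of this kind. We need no hypothesis on the topology of the surface, so the result is new also in $\R^3$. An $H$-surface is a connected embedded surface of constant mean curvature $H>0$. Zero flux is explained in Definition~\ref{flux}; it holds for every disk.

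\begin{theorem}\label{curv}
Let $X$ be a metric Lie group and let $H_0,\delta>0$. There is a constant $C=C(X,H_0,\delta)$ with the following property. If $\Sigma\subset X$ is a compact $H$-surface with nonempty boundary, zero flux and $H\geq H_0$, then
\[
|A|(p)\leq C\qquad\text{for all }p\in\Sigma\text{ with }d(p,\partial\Sigma)\geq\delta .
\]
\end{theorem}

Our main application concerns the spaces $\E$ with $\kappa\leq0$. These are $\R^3$, $\HH^2\times\R$, $\Nil$ and $\SL$, the last one with any metric whose isometry group has dimension four.

\begin{theorem}\label{main}
Let $\kappa\leq 0$, $\tau\in\R$ and $H>0$. The space $\E$ contains a properly embedded plane of constant mean curvature $H$ if and only if $4H^2+\kappa\leq0$. If $4H^2+\kappa>0$, there is $R=R(\kappa,\tau,H)$ such that every point $p$ of a compact embedded disk $\Sigma$ of constant mean curvature $H$ satisfies $d(p,\partial\Sigma)\leq R$.
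\end{theorem}

In particular, $\Nil$ contains no properly embedded plane of nonzero constant mean curvature. For large $H$, we obtain Meeks' theorem in every genus and in every metric Lie group.

\begin{theorem}\label{large}
For every metric Lie group $X$ there are $H_*,R>0$ such that the following holds for $H\geq H_*$. Every point $p$ of a compact $H$-surface $\Sigma$ with nonempty boundary and zero flux satisfies $d(p,\partial\Sigma)\leq R/H$. Consequently, every properly embedded $H$-surface with zero flux is compact, and no properly embedded $H$-surface has finite topology and exactly one end.
\end{theorem}

In $\R^3$ the restriction on $H$ disappears by scaling. Together with Alexandrov's theorem, this shows that round spheres are the only properly embedded $H$-surfaces of zero flux in $\R^3$. For a different nonvanishing result for the flux, see \cite{MMP}.

Two questions are not settled here. For $H<H_*$ we prove Meeks' conjecture only for planes in $\E$. Moreover, our estimates use the ambient distance, so they do not cover complete surfaces that are not proper. For disks in $\R^3$, intrinsic estimates are given in \cite{MT2}.

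We take our strategy from N.~Gro{\ss}e and R.~Nakad \cite{GN}, who extended the Dirac eigenvalue estimate of O.~Hijazi, S.~Montiel and X.~Zhang \cite{HMZ} to noncompact boundaries of bounded geometry. They solve a boundary value problem with data adapted to the noncompact boundary and insert the solution into a Reilly inequality, where the mean curvature appears as a coercive boundary term. We do the same, with the Laplacian in place of the Dirac operator. For closed surfaces, this use of the Reilly formula goes back to \cite{Re,CW,Ros}; see \cite{Sun} for small constant mean curvature in positive Ricci curvature.

Three obstacles occur in our setting. The Ricci curvature has no sign, the formula has to be localized, and bounded geometry is what we want to prove and cannot be assumed. Our boundary data are the potentials of the flux, wrapped around circles so that they become bounded. They can be chosen so that $A$ enters the Reilly formula only through its trace. We then control the $L^3$-norm of the gradient of the solution, while the area and all error terms are at most quadratic in this gradient. This gives an area bound and, from it, bounded geometry. A second boundary value problem, now on a complete domain with noncompact boundary, leads to Theorem~\ref{large}.

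The paper is organized in the following way. Section~\ref{prelim} fixes notation and collects the results we quote. In Section~\ref{reilly} we derive the estimate for the boundary value problem, and in Section~\ref{area} we deduce the area and curvature bounds. Section~\ref{domains} examines the domains that arise as limits. Theorems~\ref{large} and~\ref{curv} are proved in Section~\ref{sec_large}, and Theorem~\ref{main} in Section~\ref{sec_main}.

\section{Notations and preliminaries}\label{prelim}

In this section, we review what we need about $H$-surfaces, their flux and the ambient spaces. Volume and area forms are denoted by $dv$ and $ds$, and are omitted from integrals. Open intrinsic balls of a surface are denoted by $\cB_r(p)$.

\medskip
\paragraph{\bf $H$-surfaces.} On an $H$-surface $\Sigma$ we choose the unit normal $\nu$ opposite to the mean curvature vector. Thus $A=\nabla\nu$ has trace $2H$. We orient $\Sigma$ by $ds=\iota_\nu dv$ and write $*$ for its Hodge star. If $\Sigma$ has no boundary and is properly embedded in an open set $O$ diffeomorphic to a ball, then $O\setminus\Sigma$ has two components. The one for which $\nu$ is the outer normal is the {\it mean convex side}.

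We use the following comparison principle. If smooth closed domains $E\subset E'$ share a boundary point, then at this point the inward mean curvature of $\partial E$ is at least that of $\partial E'$. In particular:
\begin{itemize}
\item[(CP)] Two smooth closed domains with disjoint interiors cannot touch if their mean curvature vectors are nonzero and point outward.
\end{itemize}

\medskip
\paragraph{\bf The flux.} A metric Lie group $X$ is diffeomorphic to $\R^3$ or $S^3$, see \cite{MP}. For a Killing field $K$, the closed form $\iota_Kdv$ therefore has a primitive $\beta_K$, unique up to an exact form. On an $H$-surface we have $\operatorname{div}_\Sigma K^\top=-2H\langle K,\nu\rangle$. Hence the $1$-form
\[
\omega_K=*K^\flat+2H\beta_K
\]
is closed on $\Sigma$. Here and below, ambient forms are restricted to $\Sigma$ before $*$ is applied. The periods of $\omega_K$ are the fluxes of \cite{KKS}.

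\begin{definition}\label{flux}
An $H$-surface has {\it zero flux} if $\omega_K$ is exact for every Killing field $K$.
\end{definition}

This property is preserved by isometries, by rescaling the metric and by passing to subdomains.

\medskip
\paragraph{\bf Rescaling.} Let $X_\lambda$ be $X$ with all lengths multiplied by $\lambda$. We use normal coordinates $x=(x_1,x_2,x_3)$ at the identity and write $B_r=\{|x|<r\}$. Let $K_1,K_2,K_3$ be the right invariant fields equal to $\partial_1,\partial_2,\partial_3$ at the identity. They are Killing fields. Let $\beta_i$ be the primitive of $\iota_{K_i}dv$ given on a coordinate ball by the Poincar\'e lemma.

As $\lambda\to\infty$, the metric $g$ of $X_\lambda$, the fields $K_i$ and the forms $\beta_i$ converge smoothly on every fixed ball to their Euclidean counterparts. In $\R^3$ and for $H=1$, the forms $-\omega_{K_i}$ are the components of $(\nu-x)\times dx$.

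\medskip
\paragraph{\bf The spaces $\E$.} For $\kappa\leq0$, the space $\E$ is a metric Lie group diffeomorphic to $\R^3$. It has a Riemannian submersion $\pi$, with bundle curvature $\tau$, onto the complete simply connected surface of curvature $\kappa$. The fibers are geodesics. They are the orbits of the flow $\Phi_t$ of a unit Killing field $\xi$, and $\Phi_t$ commutes with left translations. We need the following facts, due to U.~Abresch and H.~Rosenberg and, in $\R^3$, to H.~Hopf.

\begin{theorem}[\cite{AR1,AR2}, see also \cite{DM}]\label{AR}
Let $\kappa\leq0$ and $4H^2+\kappa>0$. Then $\E$ contains an embedded rotational sphere of constant mean curvature $H$. Every immersed surface of constant mean curvature $H$ carries a holomorphic quadratic differential $Q$, which is a fixed linear combination of the $(2,0)$-parts of $A$ and $\xi^\flat\otimes\xi^\flat$. If the surface is complete and connected and $Q\equiv0$, then it is a rotational sphere.
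\end{theorem}

\paragraph{\bf Algebraic curves and minimal ends.} We also use two classical results.

\begin{theorem}[\cite{St}]\label{stoll}
A closed complex curve in $\C^n$ whose area in the ball of radius $r$ is $O(r^2)$ is algebraic.
\end{theorem}

\begin{theorem}[\cite{JM,Sch}]\label{ends}
Let $S\subset\R^3$ be a complete embedded minimal surface of finite total curvature. After a rotation of $S$, each of its ends is a graph of the form $x_3=a\log|x'|+O(1)$ over the exterior of a disk in the plane $x'=(x_1,x_2)$. The period of $*dx_3$ around this end is $\pm2\pi a$.
\end{theorem}

\section{The Reilly formula and a boundary value problem}\label{reilly}

We begin with the weighted form of the Reilly formula \cite{Re} and recall its proof.

\begin{lemma}\label{lem_reilly}
Let $W$ be a Riemannian three-manifold whose boundary $\Sigma$ has outer normal $\nu$ and $\operatorname{tr}A=2H$. Let $u$ be smooth on $W$ with $\Delta u=c$ constant, and put $f=u|_\Sigma$. For every compactly supported Lipschitz function $\phi$,
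\begin{multline}\label{eq_reilly}
\int_W\Big(\phi\big(|\nabla^2u|^2+\operatorname{Ric}(\nabla u,\nabla u)\big)+\nabla^2u(\nabla u,\nabla\phi)\Big)\\
=\int_\Sigma\Big(\phi\big(cu_\nu-2u_\nu\Delta_\Sigma f-2Hu_\nu^2-A(\nabla f,\nabla f)\big)-u_\nu\langle\nabla f,\nabla\phi\rangle\Big).
\end{multline}
\end{lemma}

\begin{proof}
By the Bochner formula and the divergence theorem, the left side equals $\int_\Sigma\phi\,\nabla^2u(\nabla u,\nu)$. Along $\Sigma$ we have
\[
\nabla^2u(\nabla u,\nu)=\langle\nabla f,\nabla u_\nu\rangle-A(\nabla f,\nabla f)+u_\nu(c-\Delta_\Sigma f-2Hu_\nu).
\]
Integrating the first term by parts on $\Sigma$ gives the claim.
\end{proof}

Fix $\lambda_0$ so large that, for all $\lambda\geq\lambda_0$, the data $g,K_i,\beta_i$ on $B_5\subset X_\lambda$ are $C^3$-close to the Euclidean ones. For the rest of this section, let $\lambda\geq\lambda_0$ and $0<h\leq1$. Let $\Sigma$ be an $h$-surface without boundary that is properly embedded in $B_4$, and let $\Omega$ be its mean convex side.

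Given smooth functions $f_1,\dots,f_m\colon\Sigma\to\C$ with $|f_k|\leq1$, we consider the problem
\begin{equation}\label{bvp}
\left\{\begin{array}{rll}
\Delta u_k&=0&\text{on }\Omega\cap B_3,\\
u_k&=f_k&\text{on }\Sigma\cap B_3.
\end{array}\right.
\end{equation}
It has a solution with $|u_k|\leq1$ that is smooth up to $\Sigma\cap B_3$. Indeed, extend $f_k$ to a smooth function on $B_4$ of modulus at most one, and minimize the Dirichlet energy on $\Omega\cap B_3$ with these boundary values. The maximum principle and local boundary regularity give the two properties.

We write $U=(u_1,\dots,u_m)$ and, for $r\leq2$,
\[
a(r)=|\Sigma\cap B_r|,\qquad e(r)=1+\int_{\Omega\cap B_r}|\nabla U|^2 .
\]
Both quantities are finite. The next estimate involves no bound on $A$.

\begin{proposition}\label{cubic}
Assume that there are smooth positive functions $c_k$ on $B_4$ such that
\begin{equation}\label{conf}
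\sum_kc_k\operatorname{Re}(df_k\otimes d\bar f_k)=2g|_\Sigma .
\end{equation}
Assume also that $|df_k|$, $|\Delta_\Sigma f_k|$, $c_k$, $c_k^{-1}$ and $|dc_k|$ are at most $\Lambda$. Then
\[
e(r)^{3/2}\leq C(\rho-r)^{-3}\big(a(\rho)+e(\rho)\big)\qquad\text{for }1\leq r<\rho\leq2,
\]
where $C$ depends only on $X,h,m$ and $\Lambda$.
\end{proposition}

\begin{proof}
Put $t=\rho-r$. Let $0\leq\eta\leq1$ be a cut-off function supported in $B_\rho$, with $\eta=1$ on $B_r$ and $|\nabla\eta|\leq C/t$. We apply \eqref{eq_reilly} with $\phi=c_k\eta^2$ to the real and imaginary parts of $u_k$ and sum over $k$. By \eqref{conf}, the terms containing $A$ add up to $-4h\int_\Sigma\eta^2\leq0$. Hence
\begin{multline*}
\int_\Omega\eta^2|\nabla^2U|^2+h\int_\Sigma\eta^2|U_\nu|^2
\leq C\int_\Omega\eta^2|\nabla U|^2\\
+C\int_\Omega\eta(\eta+|\nabla\eta|)|\nabla U||\nabla^2U|
+C\int_\Sigma\eta(\eta+|\nabla\eta|)|U_\nu| .
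\end{multline*}
Since $h>0$, Young's inequality gives
\begin{equation}\label{b}
b(r):=\int_{\Omega\cap B_r}|\nabla^2U|^2+\int_{\Sigma\cap B_r}|U_\nu|^2\leq Ct^{-2}\big(a(\rho)+e(\rho)\big).
\end{equation}

Next we test $\Delta U=0$ with the Lipschitz function $\eta|\nabla U|\,U$. We have $|U|\leq\sqrt m$, and $|\nabla U|^2\leq|U_\nu|^2+C$ on $\Sigma$. Therefore
\begin{align*}
\int_\Omega\eta|\nabla U|^3&\leq C\int_\Sigma\eta|\nabla U|^2+C\int_\Omega\big(\eta|\nabla U||\nabla^2U|+|\nabla\eta||\nabla U|^2\big)\\
&\leq Ct^{-1}\big(a(\rho)+b(\rho)+e(\rho)\big).
\end{align*}
The volume of $\Omega$ is at most that of $B_4$. Thus H\"older's inequality yields
\begin{equation}\label{e}
e(r)^{3/2}\leq Ct^{-1}\big(a(\rho)+b(\rho)+e(\rho)\big).
\end{equation}
The claim follows from \eqref{e} for the radii $r$ and $\frac{r+\rho}2$, together with \eqref{b} for the radii $\frac{r+\rho}2$ and $\rho$.
\end{proof}

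\section{Upper bounds for the area and the curvature}\label{area}

We now use the flux to construct boundary data for \eqref{bvp}.

\begin{proposition}\label{prop_area}
After enlarging $\lambda_0$, there is $h_0=h_0(X)>0$ such that the following holds. Let $\lambda\geq\lambda_0$ and $0<h\leq h_0$. Let $\Sigma$ be an $h$-surface without boundary and with zero flux that is properly embedded in $B_4\subset X_\lambda$. Then $|\Sigma\cap B_1|\leq C(X,h)$.
\end{proposition}

\begin{proof}
Choose functions $y_i\colon\Sigma\to\R$ with $dy_i=*K_i^\flat+2h\beta_i$, and let $Z=(x,y)\colon\Sigma\to B_4\times\R^3$. Clearly $|dZ|\leq C$. Also $|\Delta_\Sigma Z|\leq C$. Indeed, the surface divergence of the restriction of an ambient $1$-form involves only its covariant derivative and the mean curvature, while the divergence of $*K_i^\flat$ is $\pm{*dK_i^\flat}$.

Let $(a^{ij})$ be the inverse of the matrix $(g(K_i,K_j))$, so that $g=\sum a^{ij}K_i^\flat\otimes K_j^\flat$. On $\Sigma$ this gives
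\begin{equation}\label{frames}
\sum_{i,j} a^{ij}\,{*K_i^\flat}\otimes{*K_j^\flat}=g|_\Sigma,\qquad \sum_{i,j} a^{ij}K_i^\flat\wedge *K_j^\flat=2\,ds .
\end{equation}
On $B_4\times\R^3$ consider the metric
\[
G=g+\sum_{i,j} a^{ij}(dy_i-2h\beta_i)\otimes(dy_j-2h\beta_j).
\]
By \eqref{frames}, $Z^*G=2g|_\Sigma$. The coefficients of $G$ depend only on $x$. They are $C^1$-close to the Euclidean ones if $\lambda_0$ is large and $h_0$ is small.

We decompose $G$ into squares, as Nash does in \cite{Na}. Let $z_1,\dots,z_6$ denote the coordinates $(x,y)$. Let $\ell_1,\dots,\ell_{36}$ be the linear forms $z_p$ and $z_p\pm z_q$, $p<q$, numbered so that $\ell_j=y_j$ for $j\leq3$. The squares $d\ell_k^2$ span the space of quadratic forms, and their sum is $11$ times the Euclidean metric. Hence
\[
G=\sum_kc_k(x)\,d\ell_k^2
\]
with smooth functions $c_k$ that are $C^1$-close to $\frac1{11}$. The functions $f_k=e^{\mathrm{i}\ell_k(Z)}$ then satisfy the assumptions of Proposition~\ref{cubic}, with $\Lambda$ depending only on $X$. Let $U$ solve \eqref{bvp} for these data.

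On $\overline\Omega\cap B_3$ define the $2$-form
\[
\Theta=\sum_{i,j=1}^3a^{ij}K_i^\flat\wedge\big(\operatorname{Im}(\bar u_j\,du_j)-2h\beta_j\big).
\]
On $\Sigma$ we have $\operatorname{Im}(\bar u_j\,du_j)=dy_j$, so $\Theta|_\Sigma=2\,ds$ by \eqref{frames}. No second derivatives of $U$ occur in $d\Theta$, and thus $|\Theta|+|d\Theta|\leq C(1+|\nabla U|^2)$. We apply Stokes' theorem to $\eta\Theta$, with $\eta$ as in the previous proof, and obtain
\begin{equation}\label{a}
a(r)\leq C(\rho-r)^{-1}e(\rho).
\end{equation}
Using an intermediate radius, Proposition~\ref{cubic} and \eqref{a} give
\[
e(r)^{3/2}\leq C(\rho-r)^{-4}e(\rho)\qquad\text{for }1\leq r<\rho\leq2 .
\]
For $r_k=2-2^{-k}$, $k\geq1$, it follows that $\log e(r_k)\leq Ck+\frac23\log e(r_{k+1})$. Since $e(2)<\infty$, iteration yields
\[
\log e(\tfrac32)\leq C\sum_{k\geq1}k\big(\tfrac23\big)^{k-1}.
\]
Now \eqref{a} bounds $a(1)$.
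\end{proof}

To pass from area to curvature, we have to identify the blow-up limits.

\begin{lemma}\label{minimal}
Let $S\subset\R^3$ be a connected properly embedded minimal surface with $|S\cap B_r|=O(r^2)$. If the forms $*dx_1,*dx_2,*dx_3$ are exact, then $S$ is flat.
\end{lemma}

\begin{proof}
Write $*dx=dx^*$. The map $F=x+\mathrm{i}x^*\colon S\to\C^3$ is holomorphic, and it is a proper embedding because its real part is. It doubles areas and satisfies $|F|\geq|x|$. By Theorem~\ref{stoll}, $F(S)$ is a smooth affine algebraic curve. So $S$ is conformally a compact Riemann surface with finitely many punctures, at which $F$ is meromorphic. The Gauss map is then meromorphic at the punctures as well, and $S$ has finite total curvature.

The hypothesis on the periods is invariant under rotations. By Theorem~\ref{ends}, after a rotation the harmonic function $x_3$ is bounded on $S$. It extends across the punctures and is therefore constant.
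\end{proof}

\begin{proposition}\label{prop_curv}
For all $H_0,\delta>0$ there is $C=C(X,H_0,\delta)$ such that every compact $H$-surface $\Sigma\subset X$ with zero flux and $H\geq H_0$ satisfies
\[
|A|(p)\leq CH\qquad\text{whenever } d(p,\partial\Sigma)\geq\delta/H .
\]
\end{proposition}

\begin{proof}
Put $h=\min\{h_0,H_0/\lambda_0,\delta/5\}$ and $\lambda=H/h$. Translate $p$ to the identity, pass to $X_\lambda$, and take the component of $\Sigma\cap B_4$ through $0$. In this way it suffices to bound $|A|(0)$ for the surfaces of Proposition~\ref{prop_area} that contain $0$, with $h$ fixed.

Suppose that $\Sigma_j\subset X_{\lambda_j}$ are such surfaces with $|A|(0)\to\infty$. Let $q_j$ maximize $(\frac12-|x|)|A|$ on $\Sigma_j\cap\overline B_{1/2}$, and let $\eps_j=|A|(q_j)^{-1}$. By Proposition~\ref{prop_area} and the monotonicity formula, the area of $\Sigma_j$ in the ball of radius $r\leq\frac14$ about $q_j$ is at most $Cr^2$.

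Dilate by $\eps_j^{-1}$ about $q_j$. The new surfaces satisfy $|A|=1$ at the center and $|A|\leq2$ on balls whose radii tend to infinity. Their mean curvatures tend to zero. By the area bound, a subsequence converges smoothly, with locally finite multiplicity, to a proper minimal surface in $\R^3$ of quadratic area growth. Two sheets of the limit cannot cross, and by the maximum principle they coincide if they touch. So the limit is embedded. Its component $S$ through the center is not flat.

The surface $S$ is two-sided and the approximating sheets are disjoint, so they are ordered over each compact connected part of $S$. Therefore every smooth loop $\gamma$ in $S$ is a limit of dilated loops $\gamma_j\subset\Sigma_j$. Before dilation, $\gamma_j$ has length $O(\eps_j)$. Zero flux and Stokes' theorem on a cone over $\gamma_j$ give
\[
\int_{\gamma_j}*K_i^\flat=-2h\int_{\gamma_j}\beta_i=O(\eps_j^2).
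\]
We divide by $\eps_j$ and pass to the limit. The fields $K_i$ subconverge to a constant basis of $\R^3$, so $\int_\gamma*dx=0$. This contradicts Lemma~\ref{minimal}.
\end{proof}

\section{On mean convex domains of bounded geometry}\label{domains}

Proposition~\ref{prop_curv} allows us to take limits far from the boundary. The limit surface may touch itself from outside, so we keep track of its mean convex side, as is done for $\R^3$ in \cite{MT3}.

\begin{definition}
An {\it $H$-domain} in a metric Lie group $X$ is a complete connected Riemannian three-manifold $W$ with nonempty boundary, together with an isometric immersion into $X$, such that:
\begin{itemize}
\item[(i)] the immersion is injective on the interior of $W$;
\item[(ii)] $\partial W$ has constant inward mean curvature $H$;
\item[(iii)] $W$ has bounded geometry, that is, $A$ and its covariant derivatives are bounded and $\partial W$ has a geodesic collar of uniform width.
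\end{itemize}
\end{definition}

Limits are understood in the pointed smooth sense, with base points on the boundary that are moved to the identity by left translations. We use the standard compactness of manifolds with uniformly bounded geometry. Condition (i) passes to limits, since two interior points with the same image would have neighbourhoods whose images overlap before the limit. In particular, if $W$ is an $H$-domain and $p_j\in\partial W$, a subsequence of $(W,p_j)$ converges to an $H$-domain.

\begin{proposition}\label{limit}
Consider one of the following two situations:
\begin{itemize}
\item[(a)] $X_j=X_{\lambda_j}$ with $\lambda_j\to\infty$, and $X_\infty=\R^3$;
\item[(b)] $X_j=X_\infty=\E$ with $\kappa\leq0$.
\end{itemize}
Fix $H>0$. Let $\Sigma_j\subset X_j$ be compact $H$-surfaces with nonempty boundary and zero flux, and let $p_j\in\Sigma_j$ satisfy $d(p_j,\partial\Sigma_j)\to\infty$. Then a subsequence of $(\Sigma_j,p_j)$ converges to a noncompact boundary component of an $H$-domain in $X_\infty$. The forms $\omega_{K_i}$ are exact on this component.
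\end{proposition}

\begin{proof}
We move $p_j$ to the identity. Choose open sets $O_j\subset X_j$, diffeomorphic to balls, that exhaust $X_\infty$ and stay at distance at least $2$ from $\partial\Sigma_j$. Let $W_j$ be the closure in $O_j$ of the mean convex side of the component of $\Sigma_j\cap O_j$ through $p_j$. By Proposition~\ref{prop_curv} and Schauder estimates, $A$ and its derivatives are uniformly bounded on $\partial W_j$.

We show that there is a uniform collar at distance at least $1$ from $\partial O_j$; compare \cite{MT4}. The focal distance is bounded below. So if there is no such collar, there are balls in $W_j$, with radii tending to zero, each of which touches $\partial W_j$ at two distinct points. For a fixed small $r_0$, an intrinsic disk of radius $2r_0$ is a graph with bounded Hessian, and it meets a small ball tangent at its center only there. Hence the intrinsic disks of radius $r_0$ about the two points are disjoint.

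These disks subconverge to two disks through a common point, which cannot be transversal there. Near this point the original disks are therefore disjoint graphs over a common plane. The small ball lies between them, so their mean curvature vectors point towards each other. In the limit this contradicts (CP).

Thus $(W_j,p_j)$ subconverges to an $H$-domain. If its boundary component through the base point were compact, then $\Sigma_j$ would contain a closed surface for large $j$. This is impossible, since $\Sigma_j$ is connected and has boundary. Finally, loops in this component are limits of loops in $\Sigma_j$, so the periods of $\omega_{K_i}$ vanish.
\end{proof}

In $\R^3$, part (ii) of the next lemma is a case of the maximum principle at infinity of A.~Ros and H.~Rosenberg \cite{RR}.

\begin{lemma}\label{structure}
Let $W$ be an $H$-domain in $\E$, where $\kappa\leq0$ and $4H^2+\kappa>0$. Then the following hold.
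\begin{itemize}
\item[(i)] The distance to $\partial W$ is bounded on $W$.
\item[(ii)] $\partial W$ is connected.
\item[(iii)] For every $r$ there is $L$ such that $d_W(p,q)\leq r$ implies $d_{\partial W}(p,q)\leq L$ for all $p,q\in\partial W$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $k=\sqrt{-\kappa}$ and fix $H'\in(k/2,H)$. For small $\eps>0$, let $W'$ be the set of points at distance at least $\eps$ from $\partial W$. The $\eps$-ball of $W$ about a point of $W'$ is mapped isometrically onto an ambient ball. Since the interior of $W$ is embedded, $W'$ is a closed domain of $\E$ with properly embedded boundary. It is diffeomorphic to $W$, and its inward mean curvature is at least $H'$. In each ambient ball of radius $\eps/2$ centered on it, $\partial W'$ consists of a single graph with bounded derivatives.

(i) By Theorem~\ref{AR}, there is a compact domain whose boundary has constant mean curvature smaller than $H'$. If (i) fails, a translate of this domain lies in the interior of $W'$. We move it by a path of left translations until it first touches $\partial W'$. This contradicts the comparison principle.

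(ii) Suppose that $\partial W'$ has two distinct components. Each of them separates $\E$. Let $E_1$ and $E_2$ be their closed sides that do not contain the interior of $W'$. These are disjoint smooth domains at positive distance from each other. Their mean curvature vectors point outward and have length at least $H'$. By the graph property above, limits of their translates are again smooth domains with this bound.

Assume first that $\pi(E_1)$ meets $\pi(E_2)$. Then
\[
m=\inf\{|t|:\Phi_t(E_1)\cap E_2\neq\emptyset\}
\]
is positive and finite. Choose $t_j\to t$ with $|t|=m$, and points $q_j\in\Phi_{t_j}(E_1)\cap E_2$. By the definition of $m$, the domains $\Phi_t(E_1)$ and $E_2$ have disjoint interiors. Both come within distance $|t_j-t|$ of $q_j$. We translate $q_j$ to the identity and pass to a limit. The limit domains contradict (CP).

Assume now that $\pi(E_1)$ and $\pi(E_2)$ are disjoint, at distance $m\geq0$. Choose $p_j\in E_1$ and $q_j\in E_2$ with $d(\pi p_j,\pi q_j)\to m$. We apply a left translation to both domains, and a vertical translation to $E_2$ alone, so that $p_j\to p$ and $q_j\to q$ with $d(p,q)=m$. The limit domains $E_1',E_2'$ have disjoint interiors, so (CP) gives $m>0$.

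The function $F(p',q')=d(\pi p',\pi q')$ attains its minimum over $E_1'\times E_2'$ at $(p,q)$. Hence $p$ and $q$ are boundary points. The outer normals there are horizontal, and $F$ decreases at unit rate in their directions. The tangent planes at $p$ and $q$ are spanned by $\xi$ and by horizontal unit vectors $v_p$, $v_q$. We choose these so that their projections are parallel along the geodesic from $\pi p$ to $\pi q$.

The fibers are geodesics, so the ambient Hessian of $F$ vanishes on $(\xi,\xi)$. Horizontal geodesics project to geodesics, so the value of the Hessian on $(v_p,v_q)$ is $2k\tanh(km/2)\leq 2k$. We add the second derivatives of $F|_{\partial E_1'\times\partial E_2'}$ in these two directions. The second fundamental forms contribute at most $-4H'$. Thus $0\leq2k-4H'$, contrary to the choice of $H'$.

(iii) Let $p_j,q_j\in\partial W$ with $d_W(p_j,q_j)\leq r$. After passing to a subsequence, $(W,p_j)$ converges to an $H$-domain, and $p_j,q_j$ converge to points of its boundary. By (ii), these points are joined by a path in the boundary. Hence $d_{\partial W}(p_j,q_j)$ is bounded along the subsequence, which proves (iii).
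\end{proof}

\section{A radius estimate for large mean curvature}\label{sec_large}

We now solve a second boundary value problem, this time on a whole $H$-domain. The argument is a noncompact version of the proof of Alexandrov's theorem in \cite{Re,Ros}. As in \cite{GN}, equality in the Reilly formula is attained only along a sequence.

\begin{proposition}\label{alex}
Let $x\colon W\to\R^3$ be a $1$-domain such that $(\nu-x)\times dx$ is exact on $\Sigma=\partial W$. Then $\Sigma$ is compact.
\end{proposition}

\begin{proof}
For $0<\eps\leq1$ put $\phi=e^{-\eps|x|}$ and
\[
I=\int_\Sigma\phi,\qquad V=\int_W\phi .
\]
Then $|d\phi|\leq\eps\phi$, and $V$ is finite because the interior of $W$ is embedded. Bounded geometry and Lemma~\ref{structure}(i) give $C^{-1}V\leq I\leq CV$. All constants in this proof are independent of $\eps$. We integrate by parts only with bounded tensors multiplied by $\phi$, which is justified by cut-off functions and dominated convergence.

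{\it Step 1: A Minkowski formula.} Let $dy=(\nu-x)\times dx$ on $\Sigma$. Choose a smooth partition of unity $(\chi_i)$ on $W$ with bounded gradients, bounded multiplicity and supports of bounded diameter. By Lemma~\ref{structure}(i), there are points $p_i\in\Sigma$ at bounded distance from the supports. Define
\[
Y_i=y(p_i)-x(p_i)\times x,\qquad Y=\sum_i\chi_iY_i .
\]
On $\Sigma$, the function $y-Y_i$ vanishes at $p_i$ and has differential $(\nu-x+x(p_i))\times dx$. By Lemma~\ref{structure}(iii), it is bounded at the points of $\Sigma$ at bounded $d_W$-distance from $p_i$. Hence $y-Y$ is bounded on $\Sigma$.

If the supports of $\chi_i$ and $\chi_l$ meet, then $Y_i-Y_l$ is bounded at $p_l$ and has bounded differential. It is therefore bounded on these supports. On the support of $\chi_l$ we have
\[
\alpha:=dY+x\times dx=\sum_i\chi_i\,(x-x(p_i))\times dx+\sum_i(Y_i-Y_l)\,d\chi_i ,
\]
so the $\R^3$-valued $1$-form $\alpha$ is bounded on $W$.

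Let $\Theta=\sum_{k=1}^3dx_k\wedge\alpha_k$. Then $d\Theta=-6\,dv$. On $\Sigma$ we have $\alpha=\nu\times dx-d(y-Y)$, and thus
\[
\Theta|_\Sigma=-2\,ds+d\langle y-Y,dx\rangle .
\]
Stokes' theorem on $W$ and on $\Sigma$ now gives
\begin{equation}\label{mink}
|2I-6V|\leq C\eps I .
\end{equation}

{\it Step 2: The boundary value problem.} The function $\varrho=d_W(\cdot,\Sigma)$ is bounded. Since $W$ is flat and $\operatorname{tr}A=2$, it satisfies $\Delta\varrho\leq-2$ in the barrier sense. Perron's method with the barriers $-\frac32\varrho$ and $0$ yields a bounded solution of
\[
\left\{\begin{array}{rll}
\Delta w&=3&\text{on }W,\\
w&=0&\text{on }\Sigma.
\end{array}\right.
\]
By bounded geometry and Schauder estimates, all derivatives of $w$ are bounded. The divergence theorem gives $\int_\Sigma\phi\,w_\nu=3V+O(\eps I)$. From \eqref{eq_reilly} and the inequality $3t-2t^2\leq2-t$ we obtain
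\[
\int_W\phi|\nabla^2w|^2\leq\int_\Sigma\phi\,(2-w_\nu)+C\eps I\leq2I-3V+C\eps I .
\]
Since $|\nabla^2w-g|^2=|\nabla^2w|^2-3$, Inequality \eqref{mink} implies
\[
\int_W\phi\,|\nabla^2w-g|^2\leq C\eps I .
\]

{\it Step 3: The limiting case.} For $p\in\Sigma$, let $D(p)$ be the integral of $|\nabla^2w-g|^2$ over the unit ball of $W$ about $p$. By Fubini's theorem and bounded geometry, $\int_\Sigma\phi D\leq C\eps I$. So there are points $p_\eps\in\Sigma$ with $D(p_\eps)\leq C\eps$.

As $\eps\to0$, a subsequence of $(W,p_\eps,w)$ converges to a $1$-domain $W_\infty$ with a function $w_\infty$. This function vanishes on $\partial W_\infty$ and satisfies $\nabla^2w_\infty=g$ near the base point. Hence an open part of $\partial W_\infty$ lies on a round sphere. The Hopf differential is holomorphic, so it vanishes on all of $\partial W_\infty$, which is therefore a sphere. By smooth convergence, $\Sigma$ contains a closed surface. Since $\Sigma$ is connected, it is compact.
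\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
If the estimate fails, there are compact $H_j$-surfaces $\Sigma_j$ with nonempty boundary and zero flux, and points $p_j\in\Sigma_j$, such that $H_j\to\infty$ and $H_j\,d(p_j,\partial\Sigma_j)\to\infty$. In $X_{H_j}$ these surfaces have mean curvature one. Proposition~\ref{limit} and Lemma~\ref{structure}(ii) give a $1$-domain in $\R^3$ with noncompact boundary on which $(\nu-x)\times dx$ is exact. This contradicts Proposition~\ref{alex}.

A noncompact properly embedded surface contains compact connected subsurfaces through a given point whose boundaries are nonempty and arbitrarily far from that point. This gives the first consequence.

Finally, let $\Sigma$ be properly embedded, of finite topology and with one end. The end is an annulus whose boundary curve bounds a compact part of $\Sigma$, so the annulus has zero flux. Choose a point $p$ in it at distance greater than $R/H$ from this curve. By properness, we can cut off the annulus along a second curve, beyond $p$, at distance greater than $R/H$ from $p$. The resulting compact annulus contradicts the estimate.
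\end{proof}

\begin{proof}[Proof of Theorem~\ref{curv}]
Let $d(p,\partial\Sigma)\geq\delta$. By Theorem~\ref{large}, $H\leq\max\{H_*,R/\delta\}$. Since $\delta\geq\delta H_0/H$, Proposition~\ref{prop_curv} gives $|A|(p)\leq C(X,H_0,\delta H_0)\,H$, and the claim follows.
\end{proof}

\section{Properly embedded planes in $\E$}\label{sec_main}

In this section, we prove Theorem~\ref{main}. We first show that a small loop in an embedded disk cannot enclose a large region.

\begin{lemma}\label{fill}
Let $\kappa\leq0$ and $4H^2+\kappa>0$. For every $L$ there is $L'$ with the following property. If $\Sigma\subset\E$ is a compact embedded disk of constant mean curvature $H$ and $q\in\Sigma$ satisfies $d(q,\partial\Sigma)\geq2L'$, then every loop in $\cB_L(q)$ is contractible in $\cB_{L'}(q)$.
\end{lemma}

\begin{proof}
Every loop in $\cB_L(q)$ is homotopic there to a product of conjugates of simple loops. So it suffices to treat Jordan curves. If the lemma fails, there are disks $\Sigma_j$, points $q_j$ with $d(q_j,\partial\Sigma_j)\geq2j$, and Jordan curves $\gamma_j\subset\cB_L(q_j)$ such that the disk $D_j\subset\Sigma_j$ bounded by $\gamma_j$ is not contained in $\cB_j(q_j)$.

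By uniformization, there is an injective holomorphic function $z_j$ on the interior of $\Sigma_j$ with $z_j(q_j)=0$ and $|dz_j|(q_j)=1$. By Proposition~\ref{prop_curv}, the balls $\cB_{L+1}(q_j)$ have uniformly bounded geometry. We apply Koebe's distortion theorem along chains of conformal charts of uniform size. This gives
\[
C^{-1}\leq|dz_j|\leq C\quad\text{and}\quad|z_j|\leq C\qquad\text{on }\cB_L(q_j),
\]
with $C$ independent of $j$.

Write the differential of Theorem~\ref{AR} as $Q=\psi_j\,dz_j^2$. Since $|Q|\leq C(1+|A|)$, the holomorphic functions $\psi_j$ are uniformly bounded on $\gamma_j$. By the maximum principle, both $\psi_j$ and $z_j$ are uniformly bounded on $D_j$. As $z_j$ is injective,
\begin{equation}\label{Q}
\int_{D_j}|Q|\leq C\,\sup_{D_j}|\psi_j|\cdot\operatorname{area}\big(z_j(D_j)\big)\leq C .
\end{equation}

Let $\sigma_j\colon[0,j]\to\Sigma_j$ be a minimizing unit speed geodesic from $q_j$ to a point of $D_j$. The union of the balls $\cB_1(\sigma_j(t))$, $L+1\leq t\leq j$, is connected and avoids $\gamma_j$. Hence it lies in $D_j$. The number of pairwise disjoint balls that can be chosen in this family tends to infinity. By \eqref{Q}, there are points $p_j$ on $\sigma_j$ with
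\[
\int_{\cB_1(p_j)}|Q|\to0\qquad\text{and}\qquad d(p_j,\partial\Sigma_j)\geq j .
\]
By Proposition~\ref{limit}, $(\Sigma_j,p_j)$ subconverges to a complete connected noncompact surface of constant mean curvature $H$. Its differential $Q$ vanishes on an open set, and hence everywhere. This contradicts Theorem~\ref{AR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $4H^2+\kappa\leq0$, the base contains a properly embedded line of constant geodesic curvature $2H$, namely a horocycle or an equidistant curve. Its preimage under $\pi$ is a properly embedded plane of constant mean curvature $H$.

Let now $4H^2+\kappa>0$. A properly embedded plane is exhausted by compact disks whose boundaries leave every compact set. So it suffices to prove the radius estimate. Suppose that it fails. Proposition~\ref{limit} and Lemma~\ref{structure} then give an $H$-domain $W$ whose boundary $\Sigma$ is connected, noncompact and a limit of disks. Lemma~\ref{fill} passes to this limit. Thus for every $L$ there is $L''$ such that, for all $q\in\Sigma$, loops in $\cB_L(q)$ are contractible in $\cB_{L''}(q)$.

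We construct a continuous retraction $P\colon W\to\Sigma$ that moves points by a bounded distance, using the usual induction over skeleta. Triangulate $W$ by simplices of diameter at most one, with $\Sigma$ as a subcomplex. Let $P$ be the identity on $\Sigma$, and send every other vertex to a nearest point of $\Sigma$. By Lemma~\ref{structure}(i), the displacement is bounded so far.

Assume that $P$ has been defined on the $k$-skeleton with bounded displacement, where $k\leq2$. Let $T$ be a $(k+1)$-simplex not contained in $\Sigma$. By Lemma~\ref{structure}(iii), $P(\partial T)$ lies in a ball $\cB_L(q)$ with $L$ independent of $T$. The map $P|_{\partial T}$ extends to a map from $T$ into $\cB_{L''}(q)$. For $k=0$ this holds because $\cB_L(q)$ is connected, and for $k=1$ it is the property above. For $k=2$ it holds because $\cB_L(q)$ is a connected noncompact surface, so that its second homotopy group vanishes. This completes the construction.

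Since $W$ is complete and $P$ has bounded displacement, $P$ is proper. The restriction map $H^2_c(W;\R)\to H^2_c(\Sigma;\R)$ therefore has the right inverse $P^*$ and is surjective. On the other hand, by Stokes' theorem every compactly supported closed $2$-form on $W$ has integral zero over $\Sigma=\partial W$. Since $H^2_c(\Sigma;\R)\cong\R$ by integration, the restriction map vanishes. This contradiction proves the theorem.
\end{proof}

\end{document}
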